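\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\PBr}{\mathrm{PBr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Fundamental groups and the $K(\pi,1)$ problem for complements of caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
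We determine the fundamental group of the complement of the complex caustic of every isolated hypersurface singularity. In corank at least two it depends only on the Milnor number $\mu$: the idempotents of the Jacobi algebra identify it with the fundamental group of the space of unordered orthogonal bases of $\bbC^\mu$. We prove the same for the discriminant of every zero-dimensional complete intersection. This settles the $K(\pi,1)$ problem in both settings: the complement is aspherical precisely in type $\mathrm{A}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Discriminants, caustics and their complements}
Let $f\colon(\bbC^n,0)\to(\bbC,0)$ have an isolated critical point with Milnor number $\mu$. The base of a versal unfolding of $f$ contains three classical hypersurfaces. The \emph{discriminant} consists of the functions with a singular zero level, the \emph{caustic} of those with a degenerate critical point, and the \emph{bifurcation diagram} of those with fewer than $\mu$ critical values. For each of them one asks what the fundamental group of the complement is, and whether the complement is a $K(\pi,1)$. For the discriminant these questions go back to Brieskorn \cite{Bri73}.

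When $f$ is simple, the complement of the discriminant is a $K(\pi,1)$ for an Artin group, by Brieskorn \cite{Bri71} and Deligne \cite{Del72}. The complement of the bifurcation diagram is then a $K(\pi,1)$ for a subgroup of finite index in a braid group, by Lyashko and Looijenga \cite{Loo74}. Beyond the simple case, L\"onne \cite{Lon07} found presentations for the discriminant complements of Brieskorn--Pham singularities.

The complement of the caustic is the space of Morse perturbations of $f$. It is also the semisimple locus of the Frobenius manifold of $f$ \cite{Her02}. Vassiliev computed its stable cohomology \cite{Vas94} and, for simple singularities, completed the enumeration of the components of its real counterpart \cite{Vas24}. In type $\mathrm{A}_\mu$ it is a configuration space, hence a $K(\pi,1)$ for the braid group $\Br_\mu$. To our knowledge, neither question had been answered for general $f$.

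The critical points of a function form a zero-dimensional complete intersection, and this leads to a second problem. K.~Saito conjectured that the discriminant of an isolated complete intersection singularity has aspherical complement. Kn\"orrer \cite{Kno82} showed that this fails for $x^2=y^2=0$, and Chen--Huang--Qiu--Yu \cite{CHQY} recently obtained further counterexamples from strata of differentials. These examples leave open which zero-dimensional complete intersections satisfy the conjecture, and what the fundamental groups are.

\subsection{Main results}
We answer both questions for all caustics and for all zero-dimensional complete intersections. Let $\cF_d$ be the space of unordered bases of $\bbC^d$ which are orthogonal for the standard symmetric bilinear form, and put $\Gamma_d:=\pi_1(\cF_d)$. For $d\geq3$ there are exact sequences
\begin{equation}
\label{eq:extensions}
1\to\Pi_d\to\Gamma_d\to S_d\to1\,,\qquad 1\to\bbZ/2\to\Pi_d\to\Lambda_d\to0\,,
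\end{equation}
where $\Lambda_d\subset\bbZ^d$ is the lattice of vectors with even coordinate sum. Away from the caustic, the primitive idempotents of the Jacobi algebra are an orthogonal basis for the residue pairing. This defines a map $\Psi$ from the complement of the caustic to $\cF_\mu$.

\begin{mainthm}[Caustics, =Theorem~\ref{thm:main}]
\label{thm:A}
Let $f$ be an isolated hypersurface singularity which is not of type $\mathrm{A}_\mu$, and let $Y$ be the complement of its caustic. Then
\[
\Psi_*\colon\pi_1(Y)\xrightarrow{\ \sim\ }\Gamma_\mu\,.
\]
In particular $\pi_1(Y)$ is virtually abelian of rank $\mu$, and depends only on $\mu$.
\end{mainthm}

The proof applies equally to deformations which are not gradients.

\begin{mainthm}[Zero-dimensional complete intersections, =Theorem~\ref{thm:main}]
\label{thm:B}
Let $Y$ be the complement of the discriminant of a zero-dimensional complete intersection germ of length $d$ and embedding dimension at least two. Then $\Psi_*\colon\pi_1(Y)\to\Gamma_d$ is an isomorphism.
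\end{mainthm}

The solution of the $K(\pi,1)$ problem follows from the torsion in $\Gamma_d$.

\begin{mainthm}[The $K(\pi,1)$ problem, =Theorem~\ref{thm:Kpi1}]
\label{thm:C}
The complement of the caustic of $f$ is aspherical if and only if $f$ is of type $\mathrm{A}_\mu$. The complement of the discriminant of a zero-dimensional complete intersection is aspherical if and only if its algebra is $\bbC[x]/(x^d)$. In all other cases, for each prime $p\leq\mu$ (respectively $p\leq d$), infinitely many homotopy groups of the complement contain an element of order $p$.
\end{mainthm}

Surjectivity of $\Psi_*$ is elementary. The link between idempotents and spin groups which it uses is familiar from Serre's work on trace forms \cite{Ser84}. For injectivity we compute the series $\mathrm{D}_\mu$ by hand and then argue by induction on the singularity. The main observation is that, in corank $n$, the collision of two labelled critical points is cut out by $n$ equations, while the locus not covered by the inductive hypothesis has codimension at least $n+2$. A local Lefschetz theorem then shows that any group element defined canonically along the collision locus is invariant under the whole monodromy. No information on the moduli of $f$ is needed.

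The use of connectivity theorems to prove that local monodromies are central comes from the solution of Zariski's problem on nodal curves by Fulton and Deligne, and its extension by Nori \cite{Del81,FL81,Nor83}. Groups of the form \eqref{eq:extensions} were found by Moishezon \cite{Moi93} in his study of branch curves of surfaces; see also \cite{ADKY} and Remark~\ref{rmk:moishezon}.

\subsection{Organisation}
Section~\ref{sec:prelim} sets up a common notation for the two problems and states the Lefschetz theorems we use. Section~\ref{sec:frame} constructs $\Psi$ and proves that $\Psi_*$ is surjective. Section~\ref{sec:D} treats type $\mathrm{D}$. The induction is carried out in Section~\ref{sec:induction}, which proves Theorems~\ref{thm:A} and~\ref{thm:B}. Theorem~\ref{thm:C} is deduced in Section~\ref{sec:Kpi1}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Versal families}
\label{sec:families}
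Let $g\colon(\bbC^n,0)\to(\bbC^n,0)$ have an isolated zero. Its \emph{length} is $d:=\dim\mathcal{O}_{\bbC^n,0}/(g)$, and its \emph{corank} is $\dim\ker \mathrm{d}g(0)$. We treat two settings together.
\begin{itemize}
\item[(Gr)] $g$ is the gradient of $f$, so that $d=\mu$. Deformations of $g$ are gradients of unfoldings of $f$. Versality refers to right equivalence together with the addition of constants.
\item[(CI)] $g$ and its deformations are arbitrary. Versality refers to contact equivalence.
\end{itemize}
Fix a versal deformation $g_t$, a small ball $D\subset\bbC^n$, and a much smaller ball $B$ in the base. For $t\in B$ the map $g_t$ has $d$ zeros in $D$, counted with multiplicity. Let $K\subset B$ be the hypersurface over which one of them is multiple. This is the caustic in case (Gr) and the discriminant in case (CI). We put
\[
Y:=B\smallsetminus K\,,\qquad G:=\pi_1(Y)\,,\qquad P:=\ker(G\to S_d)\,,
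\]
where $G\to S_d$ is the monodromy of the zeros. Let $\widehat Y\to Y$ be the covering on which the zeros are numbered $x_1,\dots,x_d$. The Jacobians $J_i:=\det \mathrm{d}g_t(x_i)$ vanish nowhere on $\widehat Y$, and their winding numbers define a homomorphism
\[
\omega\colon P\longrightarrow\bbZ^d=\bbZ e_1\oplus\dots\oplus\bbZ e_d\,.
\]

We use the standard properties of versal deformations \cite{AGV,Loo84}. Versality is equivalent to infinitesimal versality, and every versal deformation is induced from a miniversal one by a submersion. The miniversal base is unchanged by an equivalence of germs, or by the elimination of non-degenerate variables. These operations multiply the Jacobian by a unit on the germ of the total zero locus, and such a unit has a logarithm. Hence the homotopy type of $Y$, the map $G\to S_d$ and $\omega$ depend only on the singularity. In corank at most one, $Y$ is equivalent to the space of monic polynomials of degree $d$ with simple roots, which is a $K(\Br_d,1)$.

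By finite determinacy we may assume that $g$ is polynomial and that $\mathrm{d}g(0)=0$, so that the corank is $n$. The following versal family will be convenient. Fix $k\geq\max(3,d,\deg g)$. Let $\cP$ be the vector space of polynomial maps $t\colon\bbC^n\to\bbC^n$ of degree at most $k$, required to be gradients in case (Gr), and let $B$ be a ball around $g\in\cP$. Set
\[
C:=\{(x,t)\in\bbC^n\times\cP : t(x)=0\}\,,\qquad \pi\colon C\to\cP\,,\qquad c_0:=(0,g)\,.
\]
The length and corank of $c=(x,t)$ are those of the germ of $t$ at $x$. Write
\[
t(x+u)=Au+Q(u)+R(u)\,,
\]
with $A$ linear, $Q$ quadratic and $R$ of order at least three. Then $(x,A,Q,R)$ identifies $C$ with a vector space of the same dimension as $\cP$. The matrix $A$ ranges over symmetric matrices in case (Gr), and over all matrices in case (CI). The locus $C_r\subset C$ of corank at least $r$ is therefore irreducible, as is its germ at $c_0$, and
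\begin{equation}
\label{eq:codim}
\operatorname{codim}C_r=\begin{cases} r(r+1)/2 & \text{in case (Gr)},\\ r^2 & \text{in case (CI)},\end{cases}\qquad 1\leq r\leq n\,.
\end{equation}
We write $K'\subset\cP$ for the Zariski closure of $\pi(C_1)$. It is an algebraic hypersurface containing $K$.

\subsection{Meridians and local groups}
\label{sec:local}
Let $t\in B$, and let $c_1,\dots,c_r$ be the points of $C\cap(D\times B)$ over $t$. Polynomials of degree less than $d$ surject onto the coordinate ring of any subscheme of $\bbC^n$ of length $d$. Hence $(B,t)$ maps submersively to the product of the miniversal bases of the germs $c_a$. For a small ball $U$ around $t$ this gives
\begin{equation}
\label{eq:product}
\pi_1(U\smallsetminus K)=G(c_1)\times\dots\times G(c_r)\,,
\end{equation}
where $G(c)\supset P(c)$ denote the groups $G\supset P$ of the germ $c$.

Suppose that $d\geq2$. A general point of $C_1$ has length two, and by the product decomposition two multiple zeros occur only in codimension two. So at a general point of $K$ there is exactly one multiple zero, and it deforms as $x^2=s$, with $s$ a local equation of $K$. A \emph{meridian} is an element of $G$ freely homotopic to a small positive loop around $K$ at such a point. In $\Br_d$ the meridians are the positive half twists.

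\begin{lem}
\label{lem:meridians}
The meridians generate $G$ and form one conjugacy class, and $G\to S_d$ is surjective. Each meridian $\sigma$ exchanges two zeros $i,j$, fixes the others, and satisfies $\omega(\sigma^2)=e_i+e_j$.
\end{lem}
\begin{proof}
The ball $B$ is simply connected, and $K$ is irreducible because it is the image of the germ of $C_1$. This gives the first two claims. The last sentence is read off from $x^2=s$. The manifold $C\cap(D\times B)$ is connected, since each of its components maps onto $B$ and so contains $c_0$. The image of $G$ in $S_d$ is thus transitive and generated by transpositions, hence equal to $S_d$.
\end{proof}

The groups $\pi_1(Y,t)$ form a locally constant sheaf $\cG$ on $Y$, whose monodromy is conjugation. For $c$ as in \eqref{eq:product} we have a homomorphism
\[
\iota_c\colon G(c)\longrightarrow G\,,
\]
which is a morphism of locally constant sheaves on $U\smallsetminus K$ when the base point varies. It preserves meridians, permutations and winding numbers. The factor $G(c)$ of \eqref{eq:product} is generated by the meridians which exchange two zeros near $c$. Consequently, if $c'$ is close enough to $c$, then $\iota_{c'}$ factors as
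\begin{equation}
\label{eq:generisation}
G(c')\longrightarrow G(c)\xrightarrow{\ \iota_c\ }G\,,
\end{equation}
and the first map again preserves meridians, permutations and winding numbers.

\subsection{Lefschetz theorems}
\label{sec:lefschetz}
We need two forms of the Zariski--Lefschetz theorem for general sections \cite{HL73,GM88}.
\begin{itemize}
\item[(L1)] Let $(K,0)\subset(\bbC^m,0)$ be a hypersurface germ and $T$ a general linear subspace of dimension at least two. Then the local fundamental group of $T\smallsetminus K$ at $0$ surjects onto that of $\bbC^m\smallsetminus K$.
\item[(L2)] Let $M$ be the complement of an essential central hyperplane arrangement in $\bbC^m$, $m\geq4$. If a linear hyperplane $H$ contains no non-zero flat, then $\pi_1(M\cap H)\to\pi_1(M)$ is an isomorphism.
\end{itemize}
The main tool is the following version, in which the subspace is arbitrary.

\begin{thm}[{Goresky--MacPherson \cite[Part~II, \S1.3]{GM88}}]
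\label{thm:GM}
Let $X\subset\bbC^N$ be a smooth, locally closed algebraic subvariety of pure dimension, and let $p\in\overline X\smallsetminus X$. Let $H$ be an affine subspace through $p$, and $H_\delta$ its $\delta$-neighbourhood. For every sufficiently small closed ball $\bbB$ centred at $p$, and then for every sufficiently small $\delta>0$, the pair
\[
\big(X\cap\partial\bbB,\ X\cap\partial\bbB\cap H_\delta\big)
\]
is $(\dim X-\operatorname{codim}H-1)$-connected.
\end{thm}

\begin{cor}
\label{cor:extension}
In Theorem~\ref{thm:GM}, assume that $\dim X\geq\operatorname{codim}H+2$, and put $V:=\overline X\cap\partial\bbB\cap H$. Let $\cS$ be a locally constant sheaf of sets on the part of $X$ in a neighbourhood of $\bbB$. Suppose that for each $v\in V$ we are given a neighbourhood $U_v\subset\bbC^N$ and a section $s_v$ of $\cS$ on $X\cap U_v$, such that $s_{v'}=s_v$ near $v'$ whenever $v'\in V$ is close enough to $v$.

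Then every component $X_0$ of $X\cap\bbB$ contains a point $\xi$ of some $U_v$ such that $s_v(\xi)$ is fixed by $\pi_1(X_0,\xi)$.
\end{cor}
\begin{proof}
Let $j$ be the inclusion of $X$ in $\bbC^N$. The germs of the $s_v$ form a section of $j_*\cS$ over the compact set $V$. It extends to a section $s$ over an open neighbourhood $U$ of $V$. After shrinking $U$, we may assume that near each of its points $s$ agrees with some $s_v$.

By compactness, $X\cap\partial\bbB\cap H_\delta\subset U$ for small $\delta$. By the local conic structure, $X\cap\bbB$ deformation retracts onto $X\cap\partial\bbB$. Theorem~\ref{thm:GM} now shows that $X_0\cap\partial\bbB\cap H_\delta$ is non-empty and connected, and that its fundamental group surjects onto $\pi_1(X_0)$. Any of its points will do.
\end{proof}

\section{The idempotent frame}
\label{sec:frame}

\subsection{Orthogonal bases}
Let $d\geq3$, and let $\widehat\cF_d$ be the space of ordered orthogonal bases $(v_1,\dots,v_d)$ of $\bbC^d$. The group $S_d$ acts freely on it with quotient $\cF_d$. Put $\Pi_d:=\pi_1(\widehat\cF_d)$, and consider
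\[
\nu\colon\widehat\cF_d\longrightarrow(\bbC^\times)^d\,,\qquad \nu_i:=\langle v_i,v_i\rangle\,.
\]

\begin{lem}
\label{lem:frames}
The space $\widehat\cF_d$ is connected, and $\nu_*\colon\Pi_d\to\bbZ^d$ has image $\Lambda_d$ and kernel of order two. For distinct $i,j,l$, the kernel is generated by the commutator of any two elements lying over $\pm(e_i+e_j)$ and $\pm(e_j+e_l)$.
\end{lem}
\begin{proof}
The map $\nu$ is a principal $\mathrm{O}(d,\bbC)$-bundle. Since $\det(v_1,\dots,v_d)^2=\prod\nu_i$, the boundary map $\bbZ^d\to\pi_0(\mathrm{O}(d,\bbC))$ is the parity of the coordinate sum. The first sentence follows from the homotopy sequence.

Passing to the lines $\bbC v_i$ maps $\widehat\cF_d$ to $\mathrm{SO}(d,\bbC)/E$, where $E$ is the finite subgroup of diagonal matrices. The fundamental group of this quotient is the preimage of $E$ in $\mathrm{Spin}(d)$. Along a loop lying over $(m_1,\dots,m_d)$, the vector $v_i/\sqrt{\nu_i}$ is multiplied by $(-1)^{m_i}$. The two elements in the statement therefore map to $\pm\gamma_i\gamma_j$ and $\pm\gamma_j\gamma_l$, where the $\gamma_i$ are the generators of the Clifford algebra. These anticommute.
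\end{proof}

This proves \eqref{eq:extensions}.

\subsection{The frame map}
The algebras $\mathcal{O}(D)/(g_t)$ form a vector bundle of rank $d$ on $B$. The Grothendieck residue
\[
\langle a,b\rangle_t:=\operatorname{Res}\frac{ab\;\mathrm{d}x}{g_t}
\]
is a holomorphic symmetric bilinear form on this bundle, and it is non-degenerate on all of $B$ by local duality \cite[Ch.~5]{GH}. As $B$ is contractible, we can choose a continuous orthonormal trivialisation. For $t\in Y$ the form is $\sum_i a(x_i)b(x_i)/J_i$. The primitive idempotents are thus an orthogonal basis with $\nu_i=1/J_i$. We obtain the \emph{frame map}
\[
\Psi\colon Y\longrightarrow\cF_d\,,\qquad\text{with}\quad \nu_*\Psi_*=-\omega\ \text{ on }P\,.
\]
After normalising the idempotents, it is the analogue of the transition matrix between flat and canonical frames of a Frobenius manifold \cite{Dub96}.

\begin{prop}
\label{prop:surjective}
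Let $d\geq3$. The images of the squares of meridians generate $\Pi_d$, and $\Psi_*\colon G\to\Gamma_d$ is surjective. It is an isomorphism if and only if $\ker\omega$ has order at most two.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:meridians}, each $e_i+e_j$ is the winding vector of the square of a meridian. These vectors generate $\Lambda_d$, and a commutator of two such squares generates $\ker\nu_*$ by Lemma~\ref{lem:frames}. Since $G\to S_d$ is onto, so is $\Psi_*$. Finally, $\ker\omega$ is the preimage under $\Psi_*$ of the group $\ker\nu_*$ of order two.
\end{proof}

We record the information which will be passed up the induction.

\begin{lem}
\label{lem:local}
Let $c$ be a germ which either has corank at most one, or has corank at least two and bijective $\Psi_*$.
\begin{enumerate}
\item[(i)] $P(c)$ is generated by squares of meridians.
\item[(ii)] If two meridians exchange the same pair of zeros, their squares agree modulo $[P(c),P(c)]$.
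\item[(iii)] In corank at least two, $[P(c),P(c)]=\ker\omega=\{1,\eta(c)\}$. The element $\eta(c)$ is central in $G(c)$. It is the commutator of any two elements with winding vectors $e_i+e_j$ and $e_j+e_l$, for distinct $i,j,l$.
\end{enumerate}
\end{lem}
\begin{proof}
A pure braid group is generated by squares of half twists, and two half twists exchanging the same pair are conjugate by a pure braid. In corank at least two, apply Lemma~\ref{lem:frames} and Proposition~\ref{prop:surjective}.
\end{proof}

\begin{rmk}
\label{rmk:moishezon}
For $d\geq5$, the group $\Gamma_d$ is Moishezon's quotient of $\Br_d$ by the single relation
\[
\big[\sigma_2,\ (\sigma_1\sigma_3)^{-1}\sigma_2\,\sigma_1\sigma_3\big]=1\,.
\]
Indeed, Proposition~\ref{prop:surjective} in type $\mathrm{A}_d$ gives a surjection $\Br_d\to\Gamma_d$. The unordered versions of the two maps in the proof of Lemma~\ref{lem:frames} embed $\Gamma_d$ in $(\bbZ\wr S_d)\times\mathrm{Spin}(d)$. A meridian exchanging $i,j$ lands in the subgroup $(\bbZ\wr S_2)\times\mathrm{Spin}(2)$ of those two coordinates, so the relation holds in $\Gamma_d$. The pure subgroup of Moishezon's quotient has an ascending normal series with factors $\bbZ/2$, $\bbZ^{d-1}$, $\bbZ$ \cite{Moi93,ADKY}. Its surjection onto $\Pi_d$ is injective, by comparing ranks and torsion. We do not use this presentation below.
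\end{rmk}

\section{The singularities of type D}
\label{sec:D}

\subsection{A quotient of the pure braid group}
Let $\PBr_{d+1}$ be the pure braid group on strands $0,1,\dots,d$, with Artin generators $A_{ij}$ for $i<j$ \cite{Bir74}. Recall that $A_{ij}$ commutes with $A_{0l}$ if $0<l<i<j$ or $0<i<j<l$. Recall also that, for $0<i<j$,
\[
T_{ij}:=A_{0i}A_{0j}A_{ij}
\]
is the full twist of a disc containing only the points $0,i,j$. Let $\Delta_d$ be the quotient of $\PBr_{d+1}$ by the normal closure of all the $T_{ij}$, and let $a_i$ be the image of $A_{0i}$. We write $[u,v]=uvu^{-1}v^{-1}$.

\begin{lem}
\label{lem:braid}
For $d\geq4$, the group $\Delta_d$ is generated by $a_1,\dots,a_d$, and its commutator subgroup has order at most two.
\end{lem}
\begin{proof}
In $\Delta_d$ we have $A_{ij}=(a_ia_j)^{-1}$, so the $a_i$ generate. For $i<j<l$ the commutation relations give
\[
a_la_ia_j=a_ia_ja_l=a_ja_la_i\,.
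\]
Hence $a_l$ commutes with $a_ia_j$ whenever $(l,i,j)$ is in cyclic order.

Take four indices and relabel them by $\bbZ/4$ in increasing order. Then $a_l$ commutes with $a_{l+1}a_{l+2}$, with $a_{l+1}a_{l+3}$ and with $a_{l+2}a_{l+3}$. An element $a$ commutes with $uv$ exactly when $u^{-1}au=vav^{-1}$. We may therefore define
\[
z_l:=[a_{l+1}^{-1},a_l]=[a_{l+2},a_l]=[a_{l+2}^{-1},a_l]=[a_{l-1},a_l]\,.
\]
Conjugation by $a_{l+2}$ exchanges $a_l$ and $z_la_l$, so it inverts $z_l$. Since $z_{l+2}=[a_l,a_{l+2}]=z_l^{-1}$, conjugation by $a_l$ inverts $z_l$ too. It follows that
\[
z_l=[a_{l+1}^{-1},a_l]=a_{l+1}^{-1}[a_l,a_{l+1}]a_{l+1}=a_{l+1}^{-1}z_{l+1}a_{l+1}=z_{l+1}^{-1}\,.
\]
Thus $z_l=z_{l+2}=z_l^{-1}$. All commutators of two distinct generators among the four are equal to one element $z$, which satisfies $z^2=1$ and commutes with all four. Two sets of four indices which share a pair give the same $z$. So $z$ is independent of the indices, is central, and generates the commutator subgroup.
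\end{proof}

\subsection{The fundamental group}

\begin{prop}
\label{prop:D}
Let $d\geq4$. Then $\Psi_*$ is an isomorphism for the singularity $\mathrm{D}_d$ in case \textup{(Gr)}, and for the germ $(xy,\,y^2+x^{d-2})$ in case \textup{(CI)}.
\end{prop}
\begin{proof}
A miniversal deformation in case (CI) is
\begin{equation}
\label{eq:Dfamily}
\big(xy-b,\ \ y^2+sy+p(x)\big)\,,
\end{equation}
with $p$ monic of degree $d-2$. In case (Gr) we take the miniversal unfolding $xy^2-2by+\int p(x)\,\mathrm{d}x$. Up to reordering and rescaling the components, its gradient is \eqref{eq:Dfamily} with $s=0$. Both families are weighted homogeneous with positive weights, so we may let $B$ be the whole parameter space.

For $b\neq0$ the zeros are the points $(x_i,b/x_i)$, where the $x_i$ are the roots of
\[
q(x):=x^2p(x)+sbx+b^2\,.
\]
At a zero the Jacobian is
\begin{equation}
\label{eq:DJacobian}
J_i=2y_i^2+sy_i-x_ip'(x_i)=-\frac{q'(x_i)}{x_i}=-\frac1{x_i}\prod_{j\neq i}(x_i-x_j)\,.
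\end{equation}
Let $M\subset\bbC^d$ be the space of $d$-tuples of distinct non-zero numbers, so that $\pi_1(M)=\PBr_{d+1}$. In case (CI), the open set $\widehat Y_*:=\widehat Y\cap\{b\neq0\}$ is the double cover of $M$ given by $b^2=q(0)$. In case (Gr), it is the restriction of this cover to the locus $q'(0)=0$, that is, $\sum1/x_i=0$.

In the coordinates $w_i=1/x_i$, the space $M$ is the complement of the hyperplanes $w_i=0$ and $w_i=w_j$. Every non-zero flat contains a non-zero vector with entries in $\{0,1\}$, so none lies in $\sum w_i=0$. By (L2), in both cases $\pi_1(\widehat Y_*)$ is the subgroup $P'\subset\PBr_{d+1}$ of index two on which $\prod x_i$ has even winding number. The inclusion $\widehat Y_*\subset\widehat Y$ induces a surjection $P'\to P$.

We claim that this surjection kills all conjugates of the $T_{ij}$. For $b=0$ and general values of the other parameters, the zeros of \eqref{eq:Dfamily} are simple. They are the $d-2$ points $(x,0)$ with $p(x)=0$, and two points $(0,y_\pm)$ with $y_\pm\neq0$. A small loop in $b$ is therefore contractible in $\widehat Y$, for any numbering of the zeros. Along this loop two roots $x_i,x_j\approx b/y_\pm$ turn once around $0$, while the others stay close to their limits. So the loop is the full twist of a disc containing only $0,x_i,x_j$, and it is conjugate to $T_{ij}$ in $\PBr_{d+1}$. The element $T_{ij}$ commutes with $A_{0i}\notin P'$, so its conjugacy class is a single conjugacy class of $P'$. This proves the claim.

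It follows that $P$ is a quotient of a subgroup of $\Delta_d$. By \eqref{eq:DJacobian}, $\omega$ is induced by the homomorphism $\Delta_d\to\bbZ^d$ with $a_i\mapsto-e_i$. The kernel of the latter is the commutator subgroup, which has order at most two by Lemma~\ref{lem:braid}. Proposition~\ref{prop:surjective} finishes the proof.
\end{proof}

\section{The general case}
\label{sec:induction}

In each of the two settings we show that $\Psi_*$ is an isomorphism in corank $n\geq2$, by induction on $(d,n)$ in lexicographic order. The germs of corank two and length at most five are $\mathrm{D}_4$ and $\mathrm{D}_5$ in case (Gr), and $(xy,y^2+x^2)$ and $(xy,y^2+x^3)$ in case (CI). Proposition~\ref{prop:D} covers them. We therefore assume throughout this section that
\[
n\geq3\,,\qquad\text{or}\qquad n=2\ \text{ and }\ d\geq6\,.
\]
We use the family $\cP$ of Section~\ref{sec:families}. Let $W\subset C\cap(D\times B)$ be a neighbourhood of $c_0$ which is a product of balls in the coordinates $x,A,Q,R$. Let $\Sigma\subset W$ be the analytic subset of points of corank $n$ and length $d$. By the inductive hypothesis, Lemma~\ref{lem:local} applies to every $c\in W\smallsetminus\Sigma$.

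\subsection{A dimension estimate}

\begin{lem}
\label{lem:codim}
The codimension of $\Sigma$ in $C$ is at least $n+2$, and at least $\operatorname{codim}C_2+2$.
\end{lem}
\begin{proof}
For $n\geq3$ both bounds follow from $\Sigma\subset C_n$ and \eqref{eq:codim}. Let $n=2$, so that $C_2=\{A=0\}$. A point of $C_2$ has length greater than four exactly when the two components of $Q$ have a common root. This condition defines an irreducible hypersurface in $C_2$. Its equation is the resultant of two binary quadratic forms in case (CI), and the discriminant of a binary cubic in case (Gr). The hypersurface contains points of length exactly five, listed above. So the points of length at least six have codimension at least two in $C_2$, which gives both bounds.
\end{proof}

\subsection{The central involution}

\begin{prop}
\label{prop:eta}
There is a central element $\eta\in G$ with $\eta^2=1$ such that $\iota_c(\eta(c))=\eta$ for all $c\in(C_2\cap W)\smallsetminus\Sigma$.
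\end{prop}
\begin{proof}
For such a point $c$, the element $\eta(c)$ is central in the local fundamental group \eqref{eq:product}. Its image is therefore a section $\eta_c$ of $\cG$ on the complement of $K$ in a neighbourhood of $\pi(c)$. By \eqref{eq:generisation} and the description of $\eta(c)$ as a commutator in Lemma~\ref{lem:local}(iii),
\begin{equation}
\label{eq:compatible}
\eta_{c'}=\eta_c\ \text{ near }\pi(c')\,,\qquad\text{for all }c'\in C_2\text{ close enough to }c\,.
\end{equation}

By Lemma~\ref{lem:codim}, a general linear section of $C_2$ through $c_0$ of dimension two is an algebraic surface $Z$ which, near $c_0$, meets $\Sigma$ only in $c_0$. Let $Z^\circ$ be its smooth locus. We apply Corollary~\ref{cor:extension} in $\cP\times\bbC^n\times\cP$, with
\[
X:=(\cP\smallsetminus K')\times Z^\circ\,,\qquad p:=(g,c_0)\,,\qquad H:=\{(t',x,t):t'=t\}\,.
\]
Here $\dim X=\dim\cP+2=\operatorname{codim}H+2$. The sheaf is the pull-back of $\cG$ from the first factor. The set $V$ consists of points $(\pi(c),c)$ with $c\in(Z\cap W)\smallsetminus\Sigma$, and at such a point we take the pull-back of $\eta_c$. These sections are compatible by \eqref{eq:compatible}.

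By the conic structure, each component $X_0$ of $X\cap\bbB$ comes arbitrarily close to $p$. It therefore contains $(B'\smallsetminus K')\times\{z\}$ for a small ball $B'$ around $g$ and some $z\in Z^\circ$. Hence $\pi_1(X_0)\to G$ is surjective. The corollary shows that, for some $c$, a value of $\eta_c$ is central in $G$. Call it $\eta$, and regard it as a global section of $\cG$.

By \eqref{eq:compatible}, the condition $\eta_c=\eta$ is open and closed in $(C_2\cap W)\smallsetminus\Sigma$. This set is connected, being the complement of a proper analytic subset of an irreducible analytic set.
\end{proof}

The same element accounts for the commutators at points of corank one.

\begin{prop}
\label{prop:commutators}
For every $c\in W\smallsetminus\Sigma$ we have $\iota_c\big([P(c),P(c)]\big)\subset\langle\eta\rangle$.
\end{prop}
\begin{proof}
In corank at least two this follows from Lemma~\ref{lem:local}(iii) and Proposition~\ref{prop:eta}. In length at most two there is nothing to prove.

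Next let $c$ have length three. If $c'$ is a nearby point of length three, the map $G(c')\to G(c)$ in \eqref{eq:generisation} is an isomorphism. So the assertion is open and closed on the locus of length three. By \eqref{eq:generisation} again, it holds close to any point of $(C_2\cap W)\smallsetminus\Sigma$. It suffices to show that each component of the locus of length three in $W$ has such a point in its closure.

If $A$ has corank one, choose non-zero $v$ and $\xi$ with $Av=0$ and $\xi A=0$. The points of corank one and length at least three form the manifold
\[
L:=\big\{(x,A,Q,R)\in W:\ \operatorname{corank}A=1,\ \ \xi(Q(v))=0\big\}\,.
\]
Those of length greater than three form a nowhere dense analytic subset of $L$, as one sees by varying the cubic part of $R$. We may therefore work with a component $L_0$ of $L$. Choose $(x,A,Q,R)\in L_0$ with $Q\neq0$.

If $n\geq3$, vary $A$ in the linear space defined by $Av=0$ and $\xi A=0$, keeping the other coordinates fixed. In a ball of this space the matrices of corank one are connected and dense. So the closure of $L_0$ contains points of corank exactly two, and these are not in $\Sigma$.

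If $n=2$, then $\xi(Q(v))$ does not vanish identically as $A$ varies among matrices of rank one. Its zero therefore persists under small changes of $Q$, and the projection of $L_0$ to the coordinates $(x,Q,R)$ contains an open set. Scaling $A$ to zero shows that the closure of $L_0$ contains an open subset of $C_2=\{A=0\}$. By Lemma~\ref{lem:codim}, this subset is not contained in $\Sigma$. This settles length three.

Finally, let $c$ have corank one and length $m>3$, so that $G(c)=\Br_m$. The subgroup $[\PBr_m,\PBr_m]$ is the normal closure in $\Br_m$ of $[\PBr_3,\PBr_3]$. Indeed, two Artin generators sharing an index lie in a conjugate of $\PBr_3$. Two with disjoint indices commute unless they are $A_{ik}$ and $A_{jl}$ with $i<j<k<l$. In that case $A_{ik}$ commutes with a conjugate of $A_{jl}$ by an element of $\langle A_{jk},A_{jl},A_{kl}\rangle$. Since $\Br_3\subset\Br_m$ is the local group of a nearby point of length three, the assertion follows from the previous case.
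\end{proof}

\subsection{The collision locus}

\begin{prop}
\label{prop:collision}
Let $N$ be a normal subgroup of $G$, and let $e$ be an integer. Suppose that, for every $c\in W\smallsetminus\Sigma$ and every meridian $\sigma\in G(c)$, the class of $\iota_c(\sigma)^e$ in $G/N$ depends only on $c$ and on the pair of zeros exchanged by $\sigma$. Then, for meridians $\sigma\in G$, the class of $\sigma^e$ in $G/N$ depends only on the pair of zeros exchanged by $\sigma$.
\end{prop}
\begin{proof}
Let $T\subset\cP$ be a general affine subspace through $g$ of dimension $n+2$. It is not contained in $K'$, and it satisfies the conclusion of (L1). The map $\pi$ is finite near $c_0$, so by Lemma~\ref{lem:codim} the subspace $T$ meets the germ $\pi(\Sigma)$ only in $g$. We apply Corollary~\ref{cor:extension} with
\begin{gather*}
X:=\big\{(t,x_1,x_2)\in(T\smallsetminus K')\times\bbC^n\times\bbC^n:\ t(x_1)=t(x_2)=0,\ x_1\neq x_2\big\}\,,\\
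p:=(g,0,0)\,,\qquad H:=\{x_1=x_2\}\,.
\end{gather*}
The variety $X$ is \'etale over $T$. It is thus smooth of dimension $n+2=\operatorname{codim}H+2$. The sheaf is the pull-back of $\cG/N$.

A point of $V$ has the form $v=(t_0,x,x)$ with $t_0\neq g$, and $c:=(x,t_0)$ lies in $W\smallsetminus\Sigma$. For $(t,x_1,x_2)\in X$ near $v$, both $x_1$ and $x_2$ are zeros near $c$. By Lemma~\ref{lem:meridians}, some meridian $\sigma\in G(c)$, based at $t$, exchanges them. Set
\[
s_v(t,x_1,x_2):=\iota_c(\sigma)^e\bmod N\,.
\]
By hypothesis this does not depend on the choice of $\sigma$, so it is a locally constant section. The sections $s_v$ are compatible, because \eqref{eq:generisation} preserves meridians.

Near $p$, the variety $X$ is the covering of $T\smallsetminus K'$ by ordered pairs of distinct zeros. By (L1) and Lemma~\ref{lem:meridians}, $X\cap\bbB$ is connected, and its fundamental group maps onto the subgroup of $G$ fixing both zeros. The corollary yields a meridian $\sigma\in G$, exchanging say $1$ and $2$, such that $\sigma^e$ commutes modulo $N$ with every element fixing $1$ and $2$. It also commutes with $\sigma$. So it commutes modulo $N$ with the whole stabiliser of the set $\{1,2\}$.

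By Lemma~\ref{lem:meridians}, any other meridian exchanging $1$ and $2$ is conjugate to $\sigma$, necessarily by an element of this stabiliser. This proves the assertion for the pair $\{1,2\}$. The other pairs follow by conjugation.
\end{proof}

\subsection{Identification of the fundamental group}

\begin{thm}
\label{thm:main}
In both settings \textup{(Gr)} and \textup{(CI)}, if $g$ has corank at least two, then $\Psi_*\colon G\to\Gamma_d$ is an isomorphism.
\end{thm}
\begin{proof}
It remains to complete the inductive step. We apply Proposition~\ref{prop:collision} twice.

First let $N\subset P$ be the subgroup generated by the squares of all meridians, and let $e=1$. Two meridians of $G(c)$ exchanging the same pair differ by an element of $P(c)$, and $\iota_c(P(c))\subset N$ by Lemma~\ref{lem:local}(i). So the hypothesis holds. Hence $G/N$ is generated by involutions $\tau_{ij}$, one for each pair $\{i,j\}$, and conjugation permutes them through $S_d$. The $\tau_{i,i+1}$ then generate $G/N$ and satisfy the Coxeter relations of $S_d$. Therefore $G/N=S_d$, that is, $P=N$.

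Now take $N=\langle\eta\rangle$ and $e=2$. The hypothesis holds by Lemma~\ref{lem:local}(ii) and Proposition~\ref{prop:commutators}. So the squares of the meridians exchanging $i$ and $j$ have a common class $\alpha_{ij}\in P/\langle\eta\rangle$. Conjugation by $G$ permutes the $\alpha_{ij}$ through $S_d$, so they are central in $P/\langle\eta\rangle$. By the previous paragraph they generate this group, which is thus abelian.

Choose $c\in(C_2\cap W)\smallsetminus\Sigma$. It has length at least four, and $\omega$ is injective on $P(c)/\langle\eta(c)\rangle$. For four distinct zeros $i,j,k,l$ near $c$ it follows that
\[
\alpha_{ij}\alpha_{kl}=\alpha_{ik}\alpha_{jl}\,.
\]
By conjugation this holds for any four distinct indices. In particular
\[
\alpha_{2j}=\alpha_{23}\,\alpha_{1j}\,\alpha_{13}^{-1}\quad(j\geq4)\,,\qquad
\alpha_{ij}=\alpha_{1i}\,\alpha_{2j}\,\alpha_{12}^{-1}\quad(3\leq i<j)\,.
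\]
So the abelian group $P/\langle\eta\rangle$ is generated by the $d$ elements $\alpha_{23},\alpha_{12},\dots,\alpha_{1d}$. It maps under $\omega$ onto the lattice $\Lambda_d$ of rank $d$, and this map must be injective. Thus $\ker\omega=\langle\eta\rangle$, and Proposition~\ref{prop:surjective} applies.
\end{proof}

A function has corank at most one exactly when it is of type $\mathrm{A}_\mu$, and the corank of a zero-dimensional complete intersection is its embedding dimension. Theorems~\ref{thm:A} and~\ref{thm:B} follow.

\section{The \texorpdfstring{$K(\pi,1)$}{K(pi,1)} problem}
\label{sec:Kpi1}

We use the following theorem of McGibbon--Neisendorfer \cite{MN84}. Let $p$ be a prime and $X$ a simply connected space such that $H_i(X;\bbZ/p)$ is non-zero for some $i>0$ and vanishes for all large $i$. Then $\pi_i(X)$ contains an element of order $p$ for infinitely many $i$.

\begin{thm}
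\label{thm:Kpi1}
In both settings \textup{(Gr)} and \textup{(CI)}, the space $Y$ is aspherical if and only if $g$ has corank at most one. In corank at least two, for every prime $p\leq d$, the group $\pi_i(Y)$ contains an element of order $p$ for infinitely many $i$.
\end{thm}
\begin{proof}
In corank at most one, $Y$ is a $K(\Br_d,1)$. Suppose that the corank is at least two, so that $d\geq4$ and $\pi_1(Y)=\Gamma_d$.

The positively oriented real orthonormal bases form a copy of $\mathrm{SO}(d)$ in $\widehat\cF_d$, on which the alternating group $\mathfrak{A}_d$ acts freely. By the proof of Lemma~\ref{lem:frames}, $\pi_1(\mathrm{SO}(d))$ injects into $\Pi_d$. So $\pi_1(\mathrm{SO}(d)/\mathfrak{A}_d)$ is a subgroup of $\Gamma_d$ of order $d!$.

For each prime $p\leq d$, the group $\bbZ/p$ therefore acts freely on the universal cover $\widetilde Y$. If $\widetilde Y$ were $\bbZ/p$-acyclic, the quotient would have the mod $p$ homology of the group $\bbZ/p$, which is non-zero in every degree. This is impossible for a finite-dimensional manifold. The theorem of McGibbon--Neisendorfer thus applies to $\widetilde Y$.
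\end{proof}

\begin{rmk}
An analogous statement on $2$-torsion in the homotopy groups of principal strata of abelian differentials is proved in \cite{CHQY}.
\end{rmk}

\end{document}
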